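\documentclass[10pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\renewcommand{\theequation}{\thetheorem}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathfrak F}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Fcd}{\F\mathrm{cd}}
\newcommand{\ucd}{\underline{\mathrm{cd}}}
\newcommand{\Mcd}{\underline{\mathrm{cd}}_{\mathcal M}}
\newcommand{\uE}{\underline{E}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\id}{\operatorname{id}}
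\newcommand{\im}{\operatorname{im}}
\newcommand{\cok}{\operatorname{coker}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Co}{\operatorname{Co}}
\newcommand{\Ten}{\operatorname{Ten}}

\title{Mackey Functors and the Cohomological Dimension\\ of Groups with Unbounded Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every discrete group the cohomological dimension with respect to Mackey functors equals the cohomological dimension relative to the finite subgroups. This establishes the stable forms of conjectures of Nucinkis and of Kropholler and Mislin. The common dimension is shown to be subadditive in all group extensions. We also prove Holt's conjecture that a locally finite group of cardinality $\aleph_n$ has cohomological dimension $n+1$ over every field in which the orders of its elements are invertible.

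\smallskip\noindent
Key words: Mackey functor, Bredon cohomology, proper action, locally finite group.\\
Mathematics Subject Classification 2020: 20J05, 55N91, 20F50.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Our aim is to compare the cohomological dimensions of a discrete group $G$ whose finite subgroups may be arbitrarily large. Let $\uE G$ be the classifying space for proper actions. The top degree in which its Bredon cohomology can be non-trivial depends on the coefficients one admits. Arbitrary coefficient systems give $\ucd(G)$, which is finite if and only if $\uE G$ has a finite-dimensional model. Mackey functors give $\Mcd(G)$. The fixed point functors of $\Z G$-modules give Nucinkis' relative dimension $\Fcd(G)$. By \cite{MPN} we have
\begin{equation}\label{eq:chain}
\cd_{\Q}(G)\;\le\;\Fcd(G)\;\le\;\Mcd(G)\;\le\;\ucd(G).
\end{equation}

\begin{theorem}[Mackey dimension and relative dimension]\label{the:main}
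For every group $G$ we have
$$\Mcd(G)=\Fcd(G).$$
\end{theorem}

Mart\'{\i}nez-P\'erez and Nucinkis \cite{MPN} proved this for virtually torsionfree groups. Degrijse \cite{Deg} proved it when there is a bound on the lengths of chains of finite subgroups. For arbitrary groups, St.~John-Green \cite{SJG1} showed that \emph{cohomological} Mackey functors give the dimension $\Fcd(G)$. To our knowledge, it was not even known in general that $\Mcd(G)$ is finite whenever $\Fcd(G)$ is.

Nucinkis \cite{Nuc} conjectured that $\uE G$ has a finite-dimensional model if $\Fcd(G)<\infty$. The Kropholler--Mislin conjecture predicts the same conclusion if $G$ acts with finite isotropy on some finite-dimensional contractible complex (see \cite{KM}, \cite{L00}). One can ask both questions in the proper equivariant stable homotopy category of \cite{DHLPS}. A \emph{stable model for $\uE G$} is a proper $G$-spectrum which is built from cells $\Sigma^\infty(G/K\times D^j)_+$, with $K$ finite and $j\ge0$, and is equivalent to $\Sigma^\infty\uE G_+$ (see \cite{BDP}). In this form both conjectures hold.

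\begin{corollary}[The stable Nucinkis and Kropholler--Mislin conjectures]\label{cor:stable}
The minimal dimension of a stable model for $\uE G$ is $\Fcd(G)$. If there is a $d$-dimensional $\Z$-acyclic $G$-$CW$-complex with finite isotropy groups, then $\uE G$ has a stable model of dimension at most $d$.
\end{corollary}

The proof of Theorem~\ref{the:main} rests on the idea behind L\"uck's equivariant Chern character \cite[Theorem~5.2]{L05}. He splits a Mackey functor $M$ over the conjugacy classes of finite subgroups $H$. The piece at $H$ comes from the joint kernel $T_HM$ of all proper restrictions, and the double coset formula makes the relevant matrix of transfers invertible once the group orders are inverted. We keep his transfer map but work over $\Z$. Its kernel and cokernel at a finite subgroup $K$ are killed by $|K|$, so the error has finite exponent at each subgroup, although there is no uniform bound. We show that such an error has a \emph{descending} filtration which is finite at each subgroup and whose layers can be handled. Bredon cohomology is compatible with filtrations of this kind, and they replace the induction over the length.

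The next result settles the stable form of the extension problem for finite-dimensional models of $\uE G$.

\begin{theorem}[Extensions]\label{the:ext}
\begin{enumerate}
\item If $G_0\subseteq G$ has finite index, then $\Mcd(G)=\Mcd(G_0)$;
\item For every extension $1\to G_0\to G\to Q\to1$ we have
$$\Mcd(G)\le\Mcd(G_0)+\Mcd(Q).$$
\end{enumerate}
The same holds for $\Fcd$. In particular, the class of groups with a finite-dimensional stable model for $\uE G$ is closed under extensions.
\end{theorem}

For $\Fcd$ these statements were known under the additional hypothesis $\Fcd(G)<\infty$ \cite{SJG2}. Whether finiteness passes to extensions is discussed in \cite{Deg}, \cite{Gan} and \cite{SJG2}.

Finally we consider locally finite groups. Let $G$ be locally finite of cardinality $\aleph_n$, and let $k$ be a finite field whose characteristic is not the order of an element of $G$. In 1981 Holt \cite{Holt} conjectured that $\cd_k(G)=n+1$, that $H^{n+1}(G;kG)$ has cardinality $2^{\aleph_n}$, and that $H^i(G;kG)=0$ for $i\le n$. We prove the first two conjectures.

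\begin{theorem}[Holt's conjectures on the dimension and the top cohomology]\label{the:holt}
Let $n\ge0$ be an integer.
\begin{enumerate}
\item If $G$ is amenable and $|G|\ge\aleph_n$, then $\cd_R(G)\ge n+1$ for every non-zero commutative ring $R$;
\item Let $G$ be locally finite of cardinality $\aleph_n$, and let $k$ be a field whose characteristic is not the order of an element of $G$. Then $\cd_k(G)$ and all four dimensions in \eqref{eq:chain} are equal to $n+1$;
\item If in (b) the field $k$ is finite, then $H^{n+1}(G;kG)$ has cardinality $2^{\aleph_n}$.
\end{enumerate}
\end{theorem}

The equality $\cd_k(G)=n+1$ was known for $n\le1$ and for special classes such as abelian groups (see \cite{DKLT}, \cite{Holt}). Kropholler and Thomas \cite{KT} showed that it is consistent with the usual axioms of set theory. Our proof needs no additional axiom. It uses two constructions resembling the splitting functors of \cite[Section~2]{L05} over a Boolean lattice of infinite subgroups, together with a counting argument.

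We do not prove Holt's third conjecture. Nor do we prove the unstable conjectures of Nucinkis and Kropholler--Mislin, except for locally finite groups, where they follow from Theorem~\ref{the:holt}.

All groups are discrete, and modules are left modules. We write ${}^gL=gLg^{-1}$ and $WH=N_GH/H$. In contrast to \cite{L05}, we do not divide by the centralizer. The sections are:

\medskip
\begin{tabular}{ll}
\ref{sec:bredon}. & Bredon Cohomology and Relative Cohomology\\
\ref{sec:mackey}. & Mackey Functors\\
\ref{sec:split}. & The Integral Splitting Map\\
\ref{sec:torsion}. & Mackey Functors of Finite Exponent\\
\ref{sec:ext}. & Group Extensions\\
\ref{sec:holt}. & Amenable Groups and Holt's Conjectures\\
 & References
\end{tabular}

\section{Bredon Cohomology and Relative Cohomology}\label{sec:bredon}

This section fixes a simplicial model for $\uE G$ and collects the elementary properties of $\Fcd(G)$.

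A $G$-set is \emph{proper} if its isotropy groups are finite. We call it \emph{ample} if it is proper and every finite subgroup has a fixed point. For an ample $G$-set $\Delta$ let $E\Delta$ be the simplicial $G$-set whose set of $n$-simplices is $\Delta^{n+1}$. Since $(E\Delta)^K=E(\Delta^K)$, its realization is a model for $\uE G$. Any two ample $G$-sets admit $G$-maps in both directions, and any two simplicial $G$-maps into $E\Delta$ are simplicially $G$-homotopic. Hence $E\Delta$ is independent of $\Delta$ up to simplicial $G$-homotopy equivalence. Let $C_*(\Delta)$ be its chain complex, so that $C_n(\Delta)=\Z[\Delta^{n+1}]$.

A \emph{coefficient system} $N$ is a contravariant functor from the category of orbits $G/K$, with $K$ finite, to abelian groups. We write $N(K)=N(G/K)$. We extend $N$ to all proper $G$-sets by sending disjoint unions to products. The Bredon cohomology $H^*_\F(G;N)$ of $\uE G$ is the cohomology of the cochain complex
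$$C^n(N)=N(\Delta^{n+1}).$$
The functor $N\mapsto C^*(N)$ is exact and preserves products. For $d\ge 0$ we say that $N$ is \emph{$d$-acyclic} if $H^n_\F(G;N)=0$ for all $n>d$. A descending filtration $N=N^0\supseteq N^1\supseteq\cdots$ is \emph{pointwise finite} if for each finite subgroup $K$ there is $j$ with $N^j(K)=0$.

\begin{lemma}\label{lem:closure}
\begin{enumerate}
\item The class of $d$-acyclic coefficient systems is closed under products, extensions, and cokernels of injective maps between its members;
\item If $N$ has a pointwise finite descending filtration with $d$-acyclic layers $N^j/N^{j+1}$, then $N$ is $d$-acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This follows from compatibility with products and the long exact cohomology sequence.

(b) Let $c\in C^n(N)$ be a cocycle with $n>d$. Inductively choose $u_j\in C^{n-1}(N^j)$ such that $c-\delta(u_0+\dots+u_j)$ lies in $C^n(N^{j+1})$. On each orbit of $\Delta^n$ only finitely many $u_j$ are non-zero, so $u=\sum_ju_j$ is a cochain. The difference $c-\delta u$ lies in $C^n(N^j)$ for every $j$ and hence vanishes.
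\end{proof}

The fixed point functor $K\mapsto V^K$ of a $\Z G$-module $V$ has the cochain complex $\hom_{\Z G}(C_*(\Delta),V)$. By definition $\Fcd(G)$ is the least $d$ such that all fixed point functors are $d$-acyclic, or $\infty$ if there is no such $d$.

\begin{lemma}\label{lem:dim}
Put $C_*=C_*(\Delta)$. The following assertions are equivalent:
\begin{enumerate}
\item $\Fcd(G)\le d$;
\item There are $\Z G$-maps $s_n\colon C_n\to C_{n+1}$ for $n\ge d$ with $\partial s_n+s_{n-1}\partial=\id$ for all $n>d$;
\item $C_*$ is $\Z G$-chain homotopy equivalent to a complex $D_*$ concentrated in degrees $0,\dots,d$.
\end{enumerate}
In this case one can choose each $D_j$ to be a direct summand of $C_j$.
\end{lemma}

\begin{proof}
Each of (b) and (c) implies (a). Assume (a) and put $B_n=\partial C_{n+1}$. For $n\ge d$ the cocycle $\partial\in\hom_{\Z G}(C_{n+1},B_n)$ is a coboundary. This means that there is a retraction $C_n\to B_n$, so $C_n=B_n\oplus C'_n$. Since $C_*$ is exact in positive degrees, $\partial$ maps $C'_{n+1}$ isomorphically onto $B_n$. Hence $C_*$ is the direct sum of a contractible complex and the complex $C'_d\to C_{d-1}\to\dots\to C_0$. This gives (b), (c) and the last statement.
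\end{proof}

\begin{lemma}\label{lem:weyl}
We have $\Fcd(G_0)\le\Fcd(G)$ for every subgroup $G_0\subseteq G$, and $\Fcd(WH)\le\Fcd(G)$ for every finite subgroup $H\subseteq G$.
\end{lemma}

\begin{proof}
An ample $G$-set $\Delta$ is ample for $G_0$, so the first claim follows from Lemma~\ref{lem:dim}~(c). The set $\Delta^H$ is ample for $N_GH$, because $HK$ is finite for each finite $K\subseteq N_GH$. It is also ample for $WH$. Every $\Z[WH]$-module is a $\Z[N_GH]$-module, and therefore $\Fcd(WH)\le\Fcd(N_GH)$.
\end{proof}

\section{Mackey Functors}\label{sec:mackey}

We recall Mackey functors for infinite groups and describe a first supply of $d$-acyclic ones.

A \emph{Mackey functor} $M$ for $G$ assigns an abelian group $M(K)$ to every finite subgroup $K$. It comes with homomorphisms $\res^K_L$ and $\ind^K_L$ for $L\subseteq K$, and $c_g\colon M(K)\to M({}^gK)$ for $g\in G$. These are transitive and compatible with conjugation, we have $c_g=\id$ on $M(K)$ for $g\in K$, and
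$$\res^K_{K'}\circ\ind^K_L=\sum_{K'gL\in K'\backslash K/L}\ind^{K'}_{K'\cap{}^gL}\circ\res^{{}^gL}_{K'\cap{}^gL}\circ c_g .$$
Equivalently, $M$ is an additive bifunctor on proper $G$-sets with finitely many orbits which satisfies the pullback axiom. Restrictions and conjugations make $M$ a coefficient system, and $\Mcd(G)$ is the least $d$ for which all Mackey functors are $d$-acyclic \cite{MPN}. We call $M$ \emph{cohomological} if $\ind^K_L\circ\res^K_L$ is always multiplication by $[K:L]$.

\begin{example}[Invariants and coinvariants]\label{exa:co}
Let $V$ be a $\Z G$-module. Its fixed point functor is a cohomological Mackey functor, which shows $\Fcd(G)\le\Mcd(G)$. The functor of coinvariants
$$\Co(V)(S)=(\Z S\otimes_{\Z}V)_G,\qquad \Co(V)(K)=V_K,$$
is one as well. Here $S$ is a proper $G$-set with finitely many orbits, and restriction is given by summing over the fibers of a $G$-map.
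\end{example}

The next lemma is due to St.~John-Green \cite{SJG1}. We recall the argument.

\begin{lemma}\label{lem:coh}
If $\Fcd(G)\le d$, then every cohomological Mackey functor $N$ is $d$-acyclic.
\end{lemma}

\begin{proof}
The group $\hom_{\Z G}(\Z[G/K],\Z[G/L])=\Z[G/L]^K$ has a basis of orbit sums indexed by the double cosets $KgL$. Let the basis element belonging to $KgL$ act by
$$\ind^K_{K\cap{}^gL}\circ\res^{{}^gL}_{K\cap{}^gL}\circ c_g\colon N(L)\to N(K).$$
By Yoshida's theorem this is compatible with composition (see \cite{Yos}, and \cite{SJG1} for infinite $G$). For proper $G$-sets $S$ and $S'$, a $\Z G$-map $\Z S\to\Z S'$ sends each orbit into the span of finitely many orbits. It therefore induces a map $N(S')\to N(S)$. So $\Z S\mapsto N(S)$ is an additive functor which takes $C_*(\Delta)$ to $C^*(N)$. Apply it to the identity in Lemma~\ref{lem:dim}~(b).
\end{proof}

Let $H\subseteq G$ be finite and let $N$ be a Mackey functor for $WH$. Define
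$$I_HN(S)=N(S^H).$$
This is a Mackey functor for $G$, because $S\mapsto S^H$ preserves pullbacks and disjoint unions. The assignment $gK\mapsto g^{-1}Hg$ identifies the $WH$-orbits of $(G/K)^H$ with the $K$-conjugacy classes of those subgroups $L\subseteq K$ which are $G$-conjugate to $H$. The corresponding isotropy group is $N_KL/L$, transported by $g$. Since $\Delta^H$ is ample for $WH$, we have
\begin{equation}\label{eq:IH}
H^*_\F(G;I_HN)=H^*_\F(WH;N).
\end{equation}

We will use the following standard facts about the Burnside ring $A(K)$ of a finite group $K$ (see \cite{Dress} and \cite[Chapter~1]{tD}). Let $\varphi_L\colon A(K)\to\Z$ be the \emph{mark} which counts $L$-fixed points. Let $O^p(L)$ be the smallest normal subgroup of $L$ of $p$-power index, and call $L$ \emph{$p$-perfect} if $O^p(L)=L$.

\begin{itemize}
\item The marks embed $A(K)$ into $\prod_{(L)}\Z$, and the image contains $|K|\cdot\prod_{(L)}\Z$. For $a\in A(L)$ we have
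\begin{equation}\label{eq:marks}
\varphi_{K'}(\ind_L^Ka)=\sum_{gL\in(K/L)^{K'}}\varphi_{g^{-1}K'g}(a).
\end{equation}
\item We have $\varphi_L\equiv\varphi_{O^p(L)}\bmod p$. For each $p$-perfect $L\subseteq K$ there is an idempotent $e^K_L\in A(K)_{(p)}$ whose mark at $K'$ is $1$ if $O^p(K')$ is $K$-conjugate to $L$, and $0$ otherwise. As $(L)$ runs through the conjugacy classes, these idempotents are orthogonal with sum $1$.
\item If $M$ is a Mackey functor, then $M(K)$ is an $A(K)$-module, where $[K/L]$ acts by $\ind_L^K\circ\res_L^K$. Restriction and conjugation are multiplicative. The Frobenius relations $a\cdot\ind(x)=\ind(\res(a)\cdot x)$ and $\ind(b)\cdot m=\ind(b\cdot\res(m))$ hold.
\end{itemize}

\section{The Integral Splitting Map}\label{sec:split}

In this section we measure how far the splitting of \cite[Theorem~5.2]{L05} is from being an isomorphism over $\Z$. For finite groups, closely related comparisons are due to Th\'evenaz \cite{The} and Boltje \cite{Bol}.

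Let $M$ be a Mackey functor for $G$. For a finite subgroup $H$ consider the $\Z[WH]$-module
$$T_HM=\bigcap_{L\subsetneq H}\ker\bigl(\res^H_L\colon M(H)\to M(L)\bigr).$$
Define a Mackey functor
$$\widetilde M=\prod_{(H)}I_H\Co(T_HM),$$
where $(H)$ runs through the conjugacy classes of finite subgroups of $G$. At each finite subgroup only finitely many factors are non-zero.

\begin{theorem}[Integral splitting]\label{the:split}
There is a map of Mackey functors $\mu\colon\widetilde M\to M$ such that for every finite subgroup $K$ the kernel and the cokernel of $\mu(K)$ are annihilated by $|K|$.
\end{theorem}

\begin{proof}
Send $gK\otimes x$, for $gK\in(G/K)^H$ and $x\in T_HM$, to the class of $c_{g^{-1}}x$. This identifies
$$\widetilde M(K)=\Bigl(\bigoplus_{L\subseteq K}T_LM\Bigr)_K.$$
Write $[x]$ for the class of $x\in T_LM$. Under this identification induction sends $[x]$ to $[x]$, conjugation sends $[x]$ to $[c_gx]$, and
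$$\res^K_{K'}[x]=\sum_{K'g\in K'\backslash K,\ {}^gL\subseteq K'}[c_gx].$$
Define $\mu[x]=\ind_L^Kx$. This commutes with induction and conjugation. In the double coset formula for $\res^K_{K'}\ind^K_Lx$, the term of $K'gL$ vanishes unless ${}^gL\subseteq K'$, because $x\in T_LM$. If ${}^gL\subseteq K'$, then $K'gL=K'g$. Hence
\begin{equation}\label{eq:dc}
\res^K_{K'}\ind^K_Lx=\sum_{K'g\in K'\backslash K,\ {}^gL\subseteq K'}\ind^{K'}_{{}^gL}c_gx,
\end{equation}
and $\mu$ commutes with restriction.

Let $\varepsilon_L\in A(L)$ be the element with mark $|L|$ at $L$ and mark $0$ at all proper subgroups. It restricts to zero on proper subgroups. Therefore it maps $M(L)$ into $T_LM$ and annihilates all elements induced from proper subgroups. Its coefficient at $[L/L]$ is $|L|$, and all other orbits act trivially on $T_LM$. So $\varepsilon_L$ acts on $T_LM$ by multiplication with $|L|$. Define a homomorphism
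$$\nu\colon M(K)\to\widetilde M(K),\qquad m\mapsto\sum_{L\subseteq K}[\varepsilon_L\cdot\res^K_Lm].$$
It suffices to show that both composites of $\mu(K)$ and $\nu$ are multiplication by $|K|$.

By the Frobenius relation, $\mu\nu$ is multiplication by $\sum_{L\subseteq K}\ind^K_L\varepsilon_L$. By \eqref{eq:marks}, the mark of $\ind_L^K\varepsilon_L$ at $K'$ is the number of $g\in K$ with $g^{-1}K'g=L$. Summing over $L$ gives $|K|$ for every $K'$. Hence $\mu\nu=|K|\cdot\id$.

For $x\in T_LM$ we multiply \eqref{eq:dc} by $\varepsilon_{K'}$. Only the terms with ${}^gL=K'$ survive, so
$$\nu\mu[x]=\sum_{K'\subseteq K}\ \sum_{K'g\in K'\backslash K,\ {}^gL=K'}|L|\cdot[c_gx].$$
This sum has $|K|/|L|$ terms, and $[c_gx]=[x]$. Hence $\nu\mu=|K|\cdot\id$.
\end{proof}

\section{Mackey Functors of Finite Exponent}\label{sec:torsion}

We now deal with the kernel and the cokernel of $\mu$ and prove Theorem~\ref{the:main}. A Mackey functor $M$ has \emph{finite exponents} if every $M(K)$ is annihilated by some positive integer, which may depend on $K$.

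First suppose that $pM=0$ for a prime $p$. Then $A(K)_{(p)}$ acts on $M(K)$. For a $p$-perfect finite subgroup $H\subseteq G$ and a finite subgroup $K$ with $H\subseteq K\subseteq N_GH$ put
$$M_H(K/H)=e^K_H\cdot M(K).$$
For $H\subseteq K'\subseteq K$ the restriction of $e^K_H$ is $e^{K'}_H$, since $H$ is normal in $K$. So restriction, induction and conjugation by $N_GH$ respect these summands, and $M_H$ is a Mackey functor for $WH$. The next lemma is the analogue for infinite groups of the block decomposition of Th\'evenaz and Webb \cite[Section~10]{TW}.

\begin{lemma}\label{lem:blocks}
If $pM=0$, there is an isomorphism of coefficient systems
$$M\xrightarrow{\ \cong\ }\prod_{(H)}I_HM_H,$$
where $(H)$ runs through the conjugacy classes of $p$-perfect finite subgroups of $G$.
\end{lemma}

\begin{proof}
For a proper $G$-set $S$, restrict along the $G$-map $G\times_{N_GH}S^H\to S$ and multiply on each orbit by the idempotent belonging to $H$. This defines a natural map $M(S)\to M_H(S^H)$. For $S=G/K$ the product of these maps is
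$$M(K)\to\prod_{(L)}e_L^{N_KL}M(N_KL),\qquad m\mapsto\bigl(e_L^{N_KL}\cdot\res^K_{N_KL}m\bigr)_{(L)},$$
where $(L)$ runs through the $K$-conjugacy classes of $p$-perfect subgroups of $K$.

Fix $L$ and put $U=N_KL$ and $e=e_L^U$. Comparing marks gives $e\cdot\res^K_Ue^K_L=e$. So the component at $(L)$ factors through the summand $e^K_LM(K)$. We show that it maps this summand bijectively to $eM(U)$, with inverse $\ind_U^K$.

If $O^p(K')={}^gL$, then $K'\subseteq{}^gU$, and the coset $gU$ is determined by $K'$. Thus \eqref{eq:marks} gives $\ind_U^Ke=e^K_L$. It follows that
$$\ind_U^K(e\cdot\res^K_Um)=e^K_L\cdot m\qquad\text{for all }m\in M(K).$$
Conversely let $x\in eM(U)$. Then $\ind_U^Kx$ lies in $e_L^KM(K)$ by the Frobenius relation, and
$$e\cdot\res^K_U\ind^K_Ux=\sum_{UgU}\ind^U_{U\cap{}^gU}\bigl(\res(e)\cdot\res(c_ge)\cdot\res(c_gx)\bigr).$$
The mark of $\res(e)\cdot\res(c_ge)$ at $K'$ vanishes unless $L=O^p(K')={}^gL$. So only the double coset $U$ contributes, and the sum is $x$.
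\end{proof}

\begin{lemma}\label{lem:filtration}
If $pM=0$, then each $M_H$ has a pointwise finite descending filtration by Mackey subfunctors whose layers are cohomological.
\end{lemma}

\begin{proof}
All subgroups in this proof are finite and lie between $H$ and $N_GH$. Let $J(K)\subseteq A(K)$ be the kernel of $\varphi_H$. These ideals are respected by restriction and by conjugation with $N_GH$.

For $a\in J(K)$ all marks of $e^K_Ha$ are divisible by $p$, since $\varphi_{K'}(a)\equiv\varphi_H(a)=0\bmod p$ whenever $O^p(K')=H$. Thus all marks of the elements of $e^K_HJ(K)^j$ are divisible by $p^j$. Recall that $A(K)$ contains $|K|\cdot\prod\Z$. Hence $e^K_HJ(K)^j\subseteq pA(K)_{(p)}$ for large $j$, and $J(K)$ acts nilpotently on $M_H(K/H)$.

Define
$$N^j(K/H)=\sum_{H\subseteq K'\subseteq K}\ind^K_{K'}\bigl(J(K')^j\cdot M_H(K'/H)\bigr).$$
By the double coset formula $N^j$ is a Mackey subfunctor of $N^0=M_H$. Since $K$ has only finitely many subgroups, $N^j(K/H)=0$ for large $j$. The Frobenius relation gives
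$$J(K)\cdot N^j(K/H)\subseteq N^{j+1}(K/H).$$
For $H\subseteq K'\subseteq K$ the normal subgroup $H$ acts trivially on $K/K'$, so $[K/K']-[K:K']\cdot1$ belongs to $J(K)$. This shows that $N^j/N^{j+1}$ is cohomological.
\end{proof}

\begin{proposition}\label{pro:torsion}
If $\Fcd(G)\le d$, then every Mackey functor $M$ with finite exponents is $d$-acyclic.
\end{proposition}

\begin{proof}
The functor $M$ is the product of its $p$-primary parts $M_p$, because only finitely many of them are non-zero at a given subgroup. The filtration of $M_p$ by the subfunctors $p^jM_p$ is pointwise finite. By Lemma~\ref{lem:closure} we may therefore assume $pM=0$. By Lemma~\ref{lem:blocks} and \eqref{eq:IH} it suffices to show that each $M_H$ is $d$-acyclic for the group $WH$. We have $\Fcd(WH)\le d$ by Lemma~\ref{lem:weyl}. So the layers in Lemma~\ref{lem:filtration} are $d$-acyclic by Lemma~\ref{lem:coh}, and Lemma~\ref{lem:closure}~(b) applies.
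\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}]
In view of Example~\ref{exa:co}, we may assume $\Fcd(G)=d<\infty$, and we must show that every Mackey functor $M$ is $d$-acyclic. Each $\Co(T_HM)$ is a cohomological Mackey functor for $WH$. Hence $\widetilde M$ is $d$-acyclic by Lemmas~\ref{lem:weyl} and~\ref{lem:coh} and by \eqref{eq:IH}. The Mackey functors $\ker(\mu)$ and $\cok(\mu)$ have finite exponents by Theorem~\ref{the:split}, so they are $d$-acyclic by Proposition~\ref{pro:torsion}. Now apply Lemma~\ref{lem:closure}~(a) to the exact sequences
$$0\to\ker(\mu)\to\widetilde M\to\im(\mu)\to0,\qquad 0\to\im(\mu)\to M\to\cok(\mu)\to0.$$
This finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
B\'arcenas, Degrijse and Patchkoria \cite{BDP} proved that for every discrete group the minimal dimension of a stable model for $\uE G$ is $\Mcd(G)$. So the first claim follows from Theorem~\ref{the:main}.

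Let $X$ be a $d$-dimensional $\Z$-acyclic $G$-$CW$-complex with finite isotropy groups. By a theorem of Bouc \cite{Bouc} and Kropholler--Wall \cite{KW}, the augmented cellular chain complex of a finite-dimensional $\Z$-acyclic $K$-$CW$-complex is $\Z K$-contractible for every finite group $K$. Thus $C_*(X)$ and $C_*(\Delta)$ are both resolutions of $\Z$ by proper permutation modules which remain exact on $K$-invariants for all finite $K$. Since $\hom_{\Z G}(\Z[G/K],-)$ is the functor of $K$-invariants, the usual comparison argument shows that they are $\Z G$-chain homotopy equivalent. Lemma~\ref{lem:dim} gives $\Fcd(G)\le d$.
\end{proof}

\begin{remark}[The Atiyah--Hirzebruch spectral sequence]
Consider a proper $G$-cohomology theory whose coefficient systems extend to Mackey functors, for instance equivariant topological $K$-theory. In the setting of \cite{L05} such a structure forces the Atiyah--Hirzebruch spectral sequence to collapse, provided that the coefficients are rational. Theorem~\ref{the:main} gives an integral statement: the $E_2$-term for $\uE G$ is concentrated in the columns $0,\dots,\Fcd(G)$.
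\end{remark}

\section{Group Extensions}\label{sec:ext}

This section contains the proof of Theorem~\ref{the:ext}. The new point is that finiteness of the dimension passes to overgroups of finite index. Serre's argument for this uses a power of a finite-dimensional space, which is not available here. We replace it by the derived functor of tensor induction in the sense of Dold and Puppe \cite{DP}.

\begin{lemma}\label{lem:serre}
If $G_0\subseteq G$ has finite index $m$, then $\Fcd(G)\le m\cdot\Fcd(G_0)$.
\end{lemma}

\begin{proof}
Let $d=\Fcd(G_0)$ be finite and let $\Delta$ be an ample $G_0$-set. Consider the coinduced $G$-set $\Delta'=\map_{G_0}(G,\Delta)$. Its isotropy groups have finite intersection with $G_0$ and hence are finite. For finite $K\subseteq G$ the set $(\Delta')^K=\map_{G_0}(G/K,\Delta)$ is non-empty. So $\Delta'$ is ample.

Tensor induction $\Ten(V)=\bigotimes_{gG_0\in G/G_0}g\otimes V$ is a non-additive functor from $\Z G_0$-modules to $\Z G$-modules. For a $G_0$-set $S$ there is a natural isomorphism $\Ten(\Z S)\cong\Z[\map_{G_0}(G,S)]$. Applying $\Ten$ in each simplicial degree, we get $\Ten(\Z[E\Delta])\cong\Z[E\Delta']$.

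Choose $D_*$ as in Lemma~\ref{lem:dim}~(c) for $G_0$. Let $\Gamma D$ be the corresponding simplicial module under the Dold--Kan equivalence. Chain homotopies correspond to simplicial homotopies, so $\Z[E\Delta]$ and $\Gamma D$ are simplicially homotopy equivalent. Any functor applied degreewise preserves simplicial homotopies. Hence $C_*(\Delta')$ is $\Z G$-chain homotopy equivalent to the normalized complex of $\Ten(\Gamma D)$.

As a simplicial abelian group, $\Ten(\Gamma D)$ is $(\Gamma D)^{\otimes m}$. In degree $n$ it is the sum of the groups $D_{j_1}\otimes\dots\otimes D_{j_m}$, indexed by $m$-tuples of monotone surjections $[n]\to[j_i]$ with $j_i\le d$. If $n>md$, there are two consecutive elements of $[n]$ which are identified by all $m$ surjections, and the summand is degenerate. So the normalized complex vanishes above degree $md$, and Lemma~\ref{lem:dim} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:ext}]
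By Theorem~\ref{the:main} and Corollary~\ref{cor:stable} it suffices to prove (a) and (b) for $\Fcd$.

(a) By Lemmas~\ref{lem:weyl} and~\ref{lem:serre} we may assume that both dimensions are finite. St.~John-Green \cite{SJG2} proved that $\Fcd(G)$ equals the Gorenstein cohomological dimension of $G$ whenever $\Fcd(G)$ is finite. By \cite[Theorem~2.20]{Holm} it is then the largest $n$ for which $H^n(G;\Z G\otimes A)\ne0$ for some free abelian group $A$. The same applies to $G_0$. Since the index is finite, Shapiro's lemma gives $H^n(G;\Z G\otimes A)\cong H^n(G_0;\Z G_0\otimes A)$.

(b) We may assume that $a=\Fcd(G_0)$ and $b=\Fcd(Q)$ are finite. Let $\Delta$ be ample for $G$ and let $\Delta'$ be ample for $Q$. Then $\Delta\times\Delta'$ is ample for $G$. By the Eilenberg--Zilber theorem and Lemma~\ref{lem:dim} there is a $\Z G$-chain homotopy equivalence
$$C_*(\Delta\times\Delta')\simeq C_*(\Delta)\otimes D_*.$$
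Here $D_*$ is concentrated in degrees $0,\dots,b$, and each $D_j$ is a direct summand in a sum of modules $\Z[Q/L]$ with $L$ finite. Let $G_L\subseteq G$ be the preimage of such an $L$. For any $\Z G$-module $V$ we have
$$\hom_{\Z G}(C_*(\Delta)\otimes\Z[Q/L],V)\cong\hom_{\Z G_L}(C_*(\Delta),V).$$
This complex has no cohomology above degree $a$, since $\Fcd(G_L)=a$ by assertion~(a). Filtering $D_*$ by degree shows that $\hom_{\Z G}(C_*(\Delta)\otimes D_*,V)$ has no cohomology above degree $a+b$.
\end{proof}

\section{Amenable Groups and Holt's Conjectures}\label{sec:holt}

We turn to Theorem~\ref{the:holt}. A short free resolution will force a certain joint kernel to embed in a free module, and a count will show that this is impossible. Throughout this section $k$ is a field.

We use amenability in the following form. For each finite set $E\subseteq G$ there is a non-empty finite set $F\subseteq G$ with $|FE|\le2|F|$. If $G$ is locally finite, one can take $F=\langle E\rangle$.

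We also need the following observation. Let $H\subseteq H'$ be subgroups, and let $E\subseteq H'$ consist of $r$ elements from distinct cosets $He$. Let $F'\subseteq G$ be a finite set such that $f^{-1}f'\in H'$ implies $f^{-1}f'\in H$ for all $f,f'\in F'$. Then
\begin{equation}\label{eq:count}
|F'E|=r\cdot|F'|.
\end{equation}
Indeed, $fe=f'e'$ gives $f^{-1}f'=e(e')^{-1}\in H'$. This element then lies in $H$, so $e=e'$ and $f=f'$.

\begin{lemma}\label{lem:amenable}
Let $G$ be amenable and let $H\subseteq G$ be a subgroup.
\begin{enumerate}
\item If $H$ has infinite index in each of the subgroups $H_1,\dots,H_n$, then the map $k[G/H]\to\bigoplus_{i=1}^nk[G/H_i]$ induced by the projections has non-zero kernel;
\item If $H$ is infinite, then no non-zero submodule of $k[G/H]$ embeds in a free $kG$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\pi_i\colon G/H\to G/H_i$ be the projection. Choose $E_i\subseteq H_i$ consisting of $r=2n+1$ elements from distinct right cosets of $H$. Choose $F$ with $|FE_i|\le2|F|$ for all $i$. For an integer $t\ge1$ put
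$$Y_t=\{y\in G/H : |F\cap y|\ge t\},$$
so that $\sum_t|Y_t|=|F|$. In each coset $w\in G/H_i$ choose a coset $y(w)\in G/H$ for which $|F\cap y(w)|$ is maximal, and put $F_i=\bigcup_w(F\cap y(w))$. Then $\sum_t|\pi_i(Y_t)|=|F_i|$. By \eqref{eq:count} we have $r|F_i|=|F_iE_i|\le2|F|$. Therefore
$$\sum_t\sum_{i=1}^n|\pi_i(Y_t)|\le\frac{2n}{r}|F|<\sum_t|Y_t|.$$
So there is $t$ with $\sum_i|\pi_i(Y_t)|<|Y_t|$. For dimension reasons our map is not injective on the span of $Y_t$.

(b) Otherwise there are an element $z=\sum_{j=1}^b\lambda_jg_jH$ and a $kG$-map $kGz\to kG$ sending $z$ to an element $a\ne0$. Let $s$ be the size of the support of $a$. Choose $r>2bs^2$, subsets $E_j\subseteq{}^{g_j}H$ with $r$ elements, and $F$ with $|FE_j|\le2|F|$ for all $j$.

Choose $F'\subseteq F$ containing exactly one element from each left coset of ${}^{g_j}H$ that meets $F$. Applying \eqref{eq:count} to the pair $\{1\}\subseteq{}^{g_j}H$ shows that there are at most $2|F|/r$ cosets $fg_jH$ with $f\in F$. Hence the span of $Fz$ has dimension at most $2b|F|/r<|F|/s^2$.

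On the other hand, the support of $fa$ meets the support of $f'a$ for at most $s^2$ elements $f'$. So at least $|F|/s^2$ of the elements $fa$ with $f\in F$ have pairwise disjoint supports, and these are linearly independent. This is a contradiction, since $Fa$ is the image of $Fz$.
\end{proof}

Let $P_*\to k$ be a free $kG$-resolution with basis $B$, consisting of homogeneous elements. Fix a $k$-linear contraction of the augmented complex. A pair $(U,A)$ of a subgroup $U\subseteq G$ and a subset $A\subseteq B$ is \emph{closed} if $k\oplus kU\!\cdot\!A$ is stable under the differential and the contraction. In this case $kU\!\cdot\!A$ is a free $kU$-resolution of $k$. So $kG\!\cdot\!A=kG\otimes_{kU}(kU\!\cdot\!A)$ is a subcomplex of $P_*$ which resolves $k[G/U]$.

Intersections and increasing unions of closed pairs are closed. Each value of the differential or the contraction involves only finitely many elements of $G$ and $B$. Hence every subset of $G\amalg B$ of infinite cardinality $\kappa$ lies in a closed pair of cardinality $\kappa$. The use of such subresolutions goes back to the work of Osofsky \cite{Oso} and Mitchell \cite{Mit} on dimension and cardinality. The next lemma is a form of Kuratowski's free set argument.

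\begin{lemma}\label{lem:cube}
Let $n\ge1$ and $|G|\ge\aleph_n$. Then there are closed pairs $(U_1,A_1),\dots,(U_n,A_n)$ such that $H=\bigcap_jU_j$ is infinite and has infinite index in $H_i=\bigcap_{j\ne i}U_j$ for every $i$. (An empty intersection is $G$.)
\end{lemma}

\begin{proof}
We choose the pairs, together with countably infinite sets $E_i\subseteq G$, for $i=n,n-1,\dots,1$. Put $G_i=\bigcap_{j>i}U_j$. We maintain $|G_i|\ge\aleph_i$, which holds for $G_n=G$.

At step $i$ choose a closed pair $(U_i,A_i)$ with $|U_i|=\aleph_{i-1}$ such that $U_i$ contains $E_{i+1},\dots,E_n$ and a subset of $G_i$ of cardinality $\aleph_{i-1}$. Then $G_{i-1}=G_i\cap U_i$ has cardinality $\aleph_{i-1}$. Since $|G_i|>|U_i|$, we can choose a countably infinite set $E_i\subseteq G_i$ of elements from distinct right cosets of $U_i$.

At the end $H=G_0$ is infinite. The set $E_i$ lies in $U_j$ for all $j\ne i$, and its elements lie in distinct right cosets of $H$.
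\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:holt} (a) and (b)]
(a) Dividing $R$ by a maximal ideal, we may assume that $R=k$ is a field. The case $n=0$ follows from Lemma~\ref{lem:amenable}~(b) with $H=G$. Let $n\ge1$ and suppose $\cd_k(G)\le n$. By Eilenberg's trick there is a free resolution $P_*$ of length $n$. Choose closed pairs as in Lemma~\ref{lem:cube}.

For $S\subseteq\{1,\dots,n\}$ put $U_S=\bigcap_{i\in S}U_i$ and $A_S=\bigcap_{i\in S}A_i$, where $(U_\emptyset,A_\emptyset)=(G,B)$. Consider the double complex
$$kG\!\cdot\!A_{\{1,\dots,n\}}\to\dots\to\bigoplus_{|S|=2}kG\!\cdot\!A_S\to\bigoplus_{|S|=1}kG\!\cdot\!A_S\to P_*,$$
whose horizontal maps are the alternating sums of the inclusions. We compute the homology of its total complex in two ways.

Horizontally it splits over the basis elements $b\in B$. The summand of $b$ is $kG$ tensored with the augmented chain complex of the simplex on the vertex set $\{i:b\in A_i\}$. This is exact unless the vertex set is empty. So the total complex is quasi-isomorphic to
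$$\overline P_*=P_*\Big/\sum_ikG\!\cdot\!A_i.$$
This is a complex of free modules concentrated in degrees $0,\dots,n$. In particular $H_n(\overline P_*)$ is a submodule of a free module.

Vertically $kG\!\cdot\!A_S$ resolves $k[G/U_S]$. So the total complex is also quasi-isomorphic to a complex with $\bigoplus_{|S|=j}k[G/U_S]$ in degree $j$. We conclude
$$H_n(\overline P_*)\cong\ker\Bigl(k[G/H]\to\bigoplus_{i=1}^nk[G/H_i]\Bigr).$$
(In the language of \cite[Section~2]{L05}, the top derived functor of the projective splitting functor at $\emptyset$ is the injective splitting functor at $\{1,\dots,n\}$.) This kernel is non-zero by Lemma~\ref{lem:amenable}~(a). It does not embed in a free module by Lemma~\ref{lem:amenable}~(b). This is a contradiction.

(b) A locally finite group of cardinality $\aleph_n$ has an $(n+1)$-dimensional model for $\uE G$ \cite{DKLT}, so $\ucd(G)\le n+1$. The modules $k[G/K]$ with $K$ finite are projective by the assumption on $k$. Hence the cellular chain complex of this model also gives $\cd_k(G)\le n+1$. Now use (a) and \eqref{eq:chain}.
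\end{proof}

The last assertion follows from (b) by a stationary set argument of the kind used for almost free modules \cite{EM}.

\begin{proof}[Proof of Theorem~\ref{the:holt} (c)]
Let $n=0$, and write $G$ as a strictly increasing union of finite subgroups $K_j$. The Milnor sequence identifies $H^1(G;kG)$ with ${\lim}^1_j(kG)^{K_j}$, which is the cokernel of $kG\to\lim_jkG/(kG)^{K_j}$. The subspaces $(kG)^{K_j}$ decrease strictly and $kG$ is countable. So this cokernel has cardinality $2^{\aleph_0}$.

Let $n\ge1$. By (b) there is a free resolution $P_*$ of length $n+1$. After passing to a closed pair $(G,A)$, we may assume $|B|\le\aleph_n$. Then $H^{n+1}(G;kG)$ is a quotient of $\hom_{kG}(P_{n+1},kG)$ and has cardinality at most $2^{\aleph_n}$.

Write $(G,B)$ as the union of a continuous increasing chain of closed pairs $(G_\alpha,B_\alpha)$, $\alpha<\omega_n$, of cardinality less than $\aleph_n$. For $\alpha<\beta$ consider the complex of free $kG_\beta$-modules
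$$L_*^{\alpha,\beta}=kG_\beta\!\cdot\!B_\beta\,/\,kG_\beta\!\cdot\!B_\alpha.$$
The \emph{top differential} of any of these complexes is the one from degree $n+1$ to degree $n$. Call $\alpha$ \emph{bad} if there is $\beta(\alpha)>\alpha$ such that the top differential of $L_*^{\alpha,\beta(\alpha)}$ is not split injective.

We claim that the set of bad ordinals is stationary. Otherwise we can pass to a closed unbounded subchain without bad ordinals. Put $P_*^\alpha=kG\!\cdot\!B_\alpha$. We construct compatible retractions $r_\alpha$ for the top differentials of the $P_*^\alpha$. The first one exists because $\cd_k(G_\alpha)\le n$ by (b). At limit ordinals we take unions. At a successor step, extend $r_\alpha$ by zero on the new basis elements to a map $r'$. Then $\id-r'\partial$ vanishes on $P^\alpha_{n+1}$. The top differential of $P_*^{\alpha+1}/P_*^\alpha$ is split injective, so $\id-r'\partial=r''\partial$ for a map $r''$ vanishing on $P^\alpha_n$. Put $r_{\alpha+1}=r'+r''$. In the end the top differential of $P_*$ is split injective. This gives $\cd_k(G)\le n$, contrary to (b), and proves the claim.

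Intersecting with a closed unbounded set, we obtain a stationary set $\Sigma$ of bad ordinals such that $\beta(\alpha)<\alpha'$ whenever $\alpha<\alpha'$ lie in $\Sigma$. The sets $B_{\beta(\alpha)}\setminus B_\alpha$ for $\alpha\in\Sigma$ are then pairwise disjoint. For each $\alpha\in\Sigma$, assign to the elements $b$ of degree $n+1$ in $B_{\beta(\alpha)}\setminus B_\alpha$ elements $c(b)\in G\setminus G_{\beta(\alpha)}$ from pairwise distinct right cosets of $G_{\beta(\alpha)}$. This is possible since the index is $\aleph_n$. For $Y\subseteq\Sigma$ let $c_Y\colon P_{n+1}\to kG$ be the cocycle which is given by $c$ on the basis elements belonging to the ordinals in $Y$, and by zero on all others.

Suppose that $Y\setminus Y'$ is stationary and $c_Y-c_{Y'}=u\circ\partial$ for a $kG$-map $u\colon P_n\to kG$. The ordinals $\alpha$ with $u(B_\alpha\cap P_n)\subseteq kG_\alpha$ form a closed unbounded set. Choose one of them in $Y\setminus Y'$ and put $\beta=\beta(\alpha)$. Composing $u$ with the projection $kG\to k[G\setminus G_\beta]$ gives a $kG_\beta$-map
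$$\overline u\colon L_n^{\alpha,\beta}\to k[G\setminus G_\beta]$$
with $\overline u(\partial b)=c(b)$ for every basis element $b$ of $L_{n+1}^{\alpha,\beta}$. By the choice of $c$ the map $\overline u\circ\partial$ is split injective. Hence so is the top differential of $L_*^{\alpha,\beta}$, which contradicts the choice of $\beta$.

By the theorem of Ulam and Solovay \cite[Theorem~8.10]{Jech}, the set $\Sigma$ is a disjoint union of $\aleph_n$ stationary sets. Let $Y$ run through all unions of these sets. The cocycles $c_Y$ then represent $2^{\aleph_n}$ distinct cohomology classes.
\end{proof}

\end{document}
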